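\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{a4wide}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage[english]{babel}

\newtheorem{lem}{Lemma}
\newtheorem*{thm*}{Theorem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\MC}{\mathrm{MC}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Gal}{\mathrm{Gal}}

\begin{document}

\title[Everywhere good reduction in unbounded dimension]{Geometrically simple abelian varieties with everywhere good reduction over a fixed number field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over a given number field, the abelian varieties of a given dimension with everywhere good reduction form finitely many isogeny classes. We show that finiteness fails when the dimension is left free, even for geometrically simple varieties. More precisely, there are geometrically simple abelian varieties over $\mathbb{Q}$ of arbitrarily large dimension which all acquire everywhere good reduction over the same number field.
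\end{abstract}

\maketitle

\vspace{1cm}

A theorem of Faltings (\cite{Faltings} Satz 5) implies that the abelian varieties of a given dimension over a number field $K$, with good reduction at every finite place, fall into finitely many isogeny classes. For small fields it is not necessary to fix the dimension. Fontaine and Abrashkin proved that there is no such variety of positive dimension over $\Q$ (see \cite{Fontaine} and \cite{Abrashkin}). Schoof treated further fields, and showed for instance that over $\Q(\sqrt{6})$ all of them are isogenous to powers of a single elliptic curve (see \cite{Schoof01} and \cite{Schoof03}). On the automorphic side, Chenevier \cite{Chenevier} proved finiteness theorems in which the rank varies, for fields of small root discriminant. This raises the question whether
\begin{equation}\label{question}
\sup\,\{\dim A\ :\ A/K \mbox{ geometrically simple, with everywhere good reduction}\}
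\end{equation}
is finite for every number field $K$. By Faltings' theorem, this amounts to asking whether these varieties form finitely many isogeny classes altogether.

The word ``geometrically'' matters. If $K$ has an infinite class field tower \cite{GS} and carries an elliptic curve with everywhere good reduction, then the Weil restrictions along the tower have infinitely many $K$-simple factors, but over $\Qbar$ these are all isogenous to powers of the elliptic curve. It also matters that $K$ is fixed, since complex multiplication gives examples of large dimension over growing fields. To our knowledge, (\ref{question}) was not known to be infinite for any $K$. We prove here that such a field exists.

Our construction starts from the following recent result of Chenal (\cite{Chenal} Theorem 1.1), which answers a question of Bost and Charles; see also the closely related work of Keller and Pagano \cite{KP}.
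\begin{equation}\label{tower}
\parbox{0.85\textwidth}{\emph{There is an integral regular scheme $\mathcal{C}$ of dimension $2$, proper and flat over $\Z$ and admitting a section, whose \'etale fundamental group has an infinite pro-$2$ quotient $\Gamma$.}}
\end{equation}
The curves in this tower all become semistable over one number field (compare \cite{KP} \S 2.2). However, their Jacobians need not have potentially good reduction, and (\ref{tower}) says nothing about their geometrically simple factors. We solve both difficulties with a single cyclic cover
$$y^{\ell}=(x-a)h(x)$$
of the line, where $\ell$ is a large prime and the right hand side has degree exactly $\ell$. We pull it back to the whole tower and consider the Prym varieties. The polynomial $h$ is chosen so that none of them has a toric part at any prime. The number $a$ is then chosen so that the relevant factors have no unexpected endomorphisms.

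The reason for taking the degree equal to $\ell$ is that no proper nonempty set of roots has cardinality divisible by $\ell$. This is the type of condition which excludes cusps in \cite{DM}, and at the prime $\ell$ our argument is a variant of a theorem of Raynaud \cite{Raynaud}. The choice of $a$ combines Katz's middle convolution \cite{Katz} with Serre's version of Hilbert irreducibility for infinite extensions \cite{Serre}. Finer results on the monodromy of Prym varieties, for other families, can be found in \cite{LLS}. We make no attempt to compute the field $K$.

\begin{thm*}
There exist a number field $K$, an odd prime $\ell$ and a sequence $(A_n)_{n\geq 1}$ of abelian varieties over $\Q$, with $\dim A_n\rightarrow\infty$, such that every $A_n\otimes_{\Q}K$ has good reduction at all finite places of $K$.

Moreover $\End(A_{n,\Qbar})\otimes\Q$ is a subfield of $\Q(\mu_{\ell},\mu_{2^{\infty}})$ of degree less than $\dim A_n$. In particular $A_n$ is geometrically simple and not of CM type, and (\ref{question}) is infinite for $K$.
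\end{thm*}

We first recall the two tools that will be used. Let $Y$ be a smooth projective connected curve over $\C_p$, let $Y^{\an}$ be its Berkovich space, and let $t(Y)$ be the toric rank of the reduction of its Jacobian. The skeleton of a semistable model is a finite graph in $Y^{\an}$. Its first Betti number is $t(Y)$, and its complement is a disjoint union of open discs (see \cite{BLR} \S 9.2, \cite{Berkovich} Chapter 4 and \cite{BPR}). A circle embedded in $Y^{\an}$ meets no open disc, because an open disc is an increasing union of closed discs, each of which is a tree with only one boundary point. Hence
\begin{equation}\label{circles}
t(Y)=b_1(\mbox{union of all circles embedded in }Y^{\an}).
\end{equation}
The \emph{hull} of a finite subset of $\PP^{1,\an}$ is the smallest subtree containing it. An embedding $\Qbar\subset\C_p$ is fixed for every $p$, as well as an embedding $\Qbar\subset\C$.

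For a root of unity $\zeta$ and a polynomial $f$, we write $\mathcal{L}_{\zeta}(f)$ for the pull-back under $f$ of the rank one local system on $\C^{\times}$ with monodromy $\zeta$. Let $S\subset\C$ be finite, let $\mathcal{F}$ be an irreducible complex local system of rank at least $2$ on $\C\setminus S$ with finite monodromy, and let $\zeta\neq 1$. The \emph{middle convolution} $\MC_{\zeta}(\mathcal{F})$ is the local system on $\C\setminus S$ with stalks
$$\MC_{\zeta}(\mathcal{F})_a=H^1\left(\PP^1,j_*(\mathcal{F}\otimes\mathcal{L}_{\zeta}(x-a))\right),$$
where $j$ is the inclusion of $\C\setminus(S\cup\{a\})$. It has the following properties (see \cite{Katz} \S\S 2.8, 2.9 and 3.3, and \cite{DR00}, \cite{DR07} for the topological setting).
\begin{itemize}
\item[(M1)] $\MC_{\zeta}(\mathcal{F})$ is irreducible, and $\MC_{\zeta^{-1}}(\MC_{\zeta}(\mathcal{F}))\simeq\mathcal{F}$.
\item[(M2)] Let $\gamma_s$ be a simple loop around $s\in S$. Then $\MC_{\zeta}(\mathcal{F})/\MC_{\zeta}(\mathcal{F})^{\gamma_s}$ is isomorphic to $\mathcal{F}/\mathcal{F}^{\gamma_s}$, with the action of $\gamma_s$ multiplied by $\zeta$.
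\end{itemize}

\begin{proof}[Proof of the Theorem]
We begin with the construction. Let $\mathcal{C}$ and $\Gamma$ be as in (\ref{tower}). Throughout, $G$ denotes a finite continuous quotient of $\Gamma$, and $\mathcal{C}_G\rightarrow\mathcal{C}$ is the corresponding connected \'etale $G$-cover. Let $C_G\rightarrow C$ be its generic fibre. As $\mathrm{Spec}(\Z)$ is simply connected, the section of $\mathcal{C}$ lifts to $\mathcal{C}_G$. The smooth projective connected curve $C_G$ therefore has a rational point, so it is geometrically connected. Thus $\Gamma$ is a quotient of $\pi_1(C_{\Qbar})$, and it is topologically finitely generated. Note that the action of $G$ on $C_G$ is defined over $\Q$. We regard complex representations of $G$ as local systems on $C(\C)$, and we denote by $g$ the genus of $C$.

Fix $d\geq 2g+2$ and a line bundle $L$ of degree $d$ on $C$. It is very ample, so a general pencil of sections defined over $\Q$ gives a morphism $\phi:C\rightarrow\PP^1$ of degree $d$ with simple branching. By this we mean that every geometric fibre has at least $d-1$ points. Let $B\subset\PP^1(\Qbar)$ be the set of branch values, and let $\phi_G:C_G\rightarrow\PP^1$ be the composite map.

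\begin{lem}\label{push}
Let $\rho$ and $\rho'$ be nontrivial irreducible complex representations of $G$. The local system $\phi_*\rho$ on $\PP^1(\C)\setminus B$ is irreducible, and $\phi_*\rho\simeq\phi_*\rho'$ only if $\rho\simeq\rho'$.
\end{lem}

\begin{proof}
We work over $\C$. The divisor $C\times_{\PP^1}C$ on $C\times C$ is the sum of the diagonal $\Delta$ and of a divisor $Z$ in the linear system $|(L\boxtimes L)(-\Delta)|$.

The curve $Z$ is smooth. Indeed, at a point of $Z$ off the diagonal, $\phi$ is \'etale at one of the two coordinates. At a point of $Z\cap\Delta$ the fibre product has local equation $u^2=v^2$, and $Z$ is the branch $u=-v$.

The curve $Z$ is also ample. Indeed, a line bundle $M$ of degree $d-1$ is very ample, so $(M\boxtimes M)(-\Delta)$ is generated by the sections $s\boxtimes s'-s'\boxtimes s$, and $Z$ is numerically the sum of this class and an ample one. By the Lefschetz theorem, $Z$ is connected and $\pi_1(Z)\rightarrow\pi_1(C)\times\pi_1(C)$ is onto.

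Over $\PP^1\setminus B$ the fibre product is the disjoint union of dense open subsets of $\Delta$ and $Z$. Adjunction and base change therefore give
$$\Hom(\phi_*\rho,\phi_*\rho')\simeq\Hom_G(\rho,\rho')\oplus(\rho^{\vee}\boxtimes\rho')^{G\times G}=\Hom_G(\rho,\rho').$$
These local systems have finite monodromy, hence are semisimple, and the lemma follows.
\end{proof}

\begin{lem}\label{choice}
There exist a prime $\ell>\max(d,5)$ and a separable polynomial $h\in\Q[x]$ of degree $\ell-1$, with no root in $B$, having the following property. For every prime $p$, every $G$, and every open disc $E\subset\PP^{1,\an}_{\C_p}$ which misses the hull of the roots of $h$, the space $\phi_G^{-1}(E)$ is a disjoint union of open discs.
\end{lem}

\begin{proof}
Fix $p$. The reduction map $C_{\C_p}^{\an}\rightarrow\mathcal{C}\otimes\overline{\F}_p$ sends all points to closed points, except for a finite set $V_p$ of points of type $2$. The fibre of a closed point is open, and $C_G\rightarrow C$ is trivial over it because $\mathcal{C}_G\rightarrow\mathcal{C}$ is finite \'etale.

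By simultaneous semistable reduction (see \cite{ABBR} and \cite{Liu}), any finite set of points of type $2$ of $\PP^{1,\an}$ lies in a skeleton whose inverse image under $\phi$ is a skeleton of $C^{\an}$. Let $T_p$ be such a skeleton containing $\phi(V_p)$. For almost all $p$, the scheme $\mathcal{C}$ is smooth over $\Z_p$ and $\phi$ extends to a finite morphism onto $\PP^1_{\Z_p}$. For these primes we take $T_p$ to be the Gauss point alone.

Let $E$ be an open disc which misses $T_p$, and let $W$ be the component of $\PP^{1,\an}\setminus T_p$ containing it. Each component of $\phi^{-1}(W)$ is an open disc which misses $V_p$. Being connected, it reduces to a single closed point, so $C_G\rightarrow C$ is trivial over it. Thus $\phi_G^{-1}(W)$ is a disjoint union of open discs, each finite over the open disc $W$. Under a finite map of open discs, the inverse image of an open disc is a disjoint union of open discs. Hence $\phi_G^{-1}(E)$ is such a union.

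It remains to find $h$ such that the hull of its roots contains $T_p$ for every $p$. Start with two distinct rational numbers outside $B$. For almost all $p$, the path joining them passes through the Gauss point, and so contains $T_p$. For each of the remaining primes, $T_p$ is the hull of finitely many points of type $2$. Each of these points lies on a path joining two algebraic numbers outside $B$, since $\Qbar$ is dense in $\C_p$. Collecting all these numbers and their conjugates, we get a finite Galois stable set disjoint from $B$. Choose a sufficiently large prime $\ell$, add rational numbers outside $B$ until the set has $\ell-1$ elements, and let $h$ be the monic polynomial with these roots.
\end{proof}

We fix $\ell$ and $h$ as in Lemma \ref{choice}. Let $S$ consist of the roots of $h$ and the finite points of $B$, and let $U=\mathbb{A}^1_{\Q}\setminus S$. For a point $a$ of $U$ we set $f_a(x)=(x-a)h(x)$, and we let $Y_a$ be the smooth projective plane curve $y^{\ell}=f_a(x)$. The map $x:Y_a\rightarrow\PP^1$ is a $\mu_{\ell}$-cover, totally ramified over the $\ell$ roots of $f_a$ and \'etale elsewhere, including over $\infty$. Since $\phi_G$ is \'etale over these roots, the curve
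$$D_{G,a}:=C_G\times_{\PP^1}Y_a$$
is smooth. It is geometrically connected, because $D_{G,a}\rightarrow C_G$ has totally ramified points. We define
$$P_{G,a}:=\mathrm{Ker}\left(\mathrm{Jac}(D_{G,a})\longrightarrow\mathrm{Jac}(C_G)\right)^0.$$
As $a$ varies, the $D_{G,a}$ form a smooth projective curve over $U$ and the $P_{G,a}$ form an abelian scheme over $U$. Both carry an action of $G\times\mu_{\ell}$.

Our next task is to study the reduction of $P_{G,a}$ for $a\in U(\Q)$. Fix a prime $p$, which may be $2$ or $\ell$. A point of $\PP^{1,\an}_{\C_p}$ has either $1$ or $\ell$ preimages in $Y_a^{\an}$. Let $\Omega$ be the set of points with $\ell$ preimages. It is open, and the cover is trivial in a neighbourhood of each of its points.

\begin{lem}\label{split}
The set $\Omega$ is a disjoint union of open discs, and it misses the hull $T$ of the roots of $f_a$.
\end{lem}

\begin{proof}
The roots are not in $\Omega$. Let $z$ be another point of $T$. At least two components of $\PP^{1,\an}\setminus\{z\}$ contain roots. Hence one of them is a disc $\{|x-c|<r\}$ containing exactly $k$ roots, with $0<k<\ell$. Every neighbourhood of $z$ contains an annulus $\{r'<|x-c|<r\}$ on which $|f_a|$ is a constant multiple of $|x-c|^k$. The absolute value of an invertible function on this annulus is a constant multiple of an integral power of $|x-c|$. So $f_a$ is not an $\ell$-th power there, and $z\notin\Omega$.

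We claim that every $z\in\Omega$ lies in an open disc contained in $\Omega$. This is clear if $z$ has type $1$ or $4$, since open discs then form a basis of neighbourhoods. Otherwise, $z$ is the boundary point of a closed disc $\{|u|\leq r\}$ disjoint from $T$, for a suitable coordinate $u$ on $\PP^1$. For $r'>r$ close to $r$, the cover is \'etale over $\{|u|<r'\}$ and trivial over $\{r<|u|<r'\}$. Glue it along this annulus to the trivial cover of $\{|u|>r\}\cup\{u=\infty\}$. The result is a finite \'etale cover of $\PP^{1,\an}$, which is algebraic by GAGA, hence trivial. Thus $\{|u|<r'\}\subset\Omega$, as claimed.

Two open discs which miss $T$ are either nested or disjoint, and the union of a chain of such discs is an open disc. The lemma follows.
\end{proof}

By Lemmas \ref{choice} and \ref{split}, $\Omega_G:=\phi_G^{-1}(\Omega)$ is a disjoint union of open discs. Over each of them the cover $D_{G,a}^{\an}\rightarrow C_G^{\an}$ is locally trivial, hence trivial. So the inverse image $\Omega'_G$ of $\Omega_G$ in $D_{G,a}^{\an}$ is again a disjoint union of open discs.

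Now let $w\in C_G^{\an}\setminus\Omega_G$ and $z=\phi_G(w)$. We check that $w$ has only one preimage in $D_{G,a}^{\an}$. This holds if $z$ is a root of $f_a$. If it is not, then $f_a$ is not an $\ell$-th power in the completed residue field $\mathcal{H}(z)$, since $z\notin\Omega$. The degree $[\mathcal{H}(w):\mathcal{H}(z)]$ is the product of a divisor of $|G|$ and an integer at most $d$, so it is prime to $\ell$. Taking norms, we see that $f_a$ is not an $\ell$-th power in $\mathcal{H}(w)$ either, which is what we wanted. Therefore
$$D_{G,a}^{\an}\setminus\Omega'_G\longrightarrow C_G^{\an}\setminus\Omega_G$$
is a continuous bijection of compact Hausdorff spaces, that is, a homeomorphism. The two sides contain all the embedded circles of $D_{G,a}^{\an}$ and $C_G^{\an}$ respectively. From (\ref{circles}) we obtain
\begin{equation}\label{toric}
t(D_{G,a}\otimes\C_p)=t(C_G\otimes\C_p)\qquad\mbox{for all $G$ and all $p$.}
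\end{equation}

Consider now the bottom curve $D_a=C\times_{\PP^1}Y_a$. After a finite extension of the base, every model of a curve is dominated by a semistable one (\cite{Liu} Theorem 2.3). We apply this to the normalization of $\mathcal{C}$ in $D_a$. It gives a number field $K_a$ and a semistable model $\mathcal{D}$ of $D_a\otimes K_a$ over $\mathcal{O}_{K_a}$, together with a morphism $\mathcal{D}\rightarrow\mathcal{C}$ extending $D_a\rightarrow C$. For every $G$, the scheme $\mathcal{D}\times_{\mathcal{C}}\mathcal{C}_G$ is finite \'etale over $\mathcal{D}$, so it is a semistable model of $D_{G,a}\otimes K_a$.

It follows that $\mathrm{Jac}(D_{G,a})$ has semi-abelian reduction at all finite places of $K_a$ (see \cite{BLR} Chapter 9). This Jacobian is isogenous to $\mathrm{Jac}(C_G)\times P_{G,a}$. Hence $P_{G,a}$ has semi-abelian reduction too, and its toric rank is zero by (\ref{toric}). In summary, for every $a\in U(\Q)$,
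\begin{equation}\label{good}
P_{G,a}\otimes K_a\mbox{ has everywhere good reduction, for all }G.
\end{equation}

\medskip

We turn to the endomorphisms, starting with the monodromy of the family. Let $\Lambda$ be the topological fundamental group of $U(\C)$. It is generated by simple loops $\gamma_s$ around the points $s\in S$. For $\zeta\in\mu_{\ell}(\C)$ with $\zeta\neq1$, and for a nontrivial irreducible complex representation $\rho$ of $G$, we set
$$\mathcal{F}_{\zeta,\rho}:=\phi_*\rho\otimes\mathcal{L}_{\zeta}(h)\qquad\mbox{and}\qquad V_{\zeta,\rho}:=\MC_{\zeta}(\mathcal{F}_{\zeta,\rho}).$$
By Lemma \ref{push}, $\mathcal{F}_{\zeta,\rho}$ is irreducible of rank $d\dim\rho\geq2$. So $V_{\zeta,\rho}$ is an irreducible representation of $\Lambda$, by (M1).

Decompose the direct image of the constant sheaf under $D_{G,a}\rightarrow\PP^1$ with respect to $G\times\mu_{\ell}$. Since $\mathcal{L}_{\zeta}(f_a)=\mathcal{L}_{\zeta}(h)\otimes\mathcal{L}_{\zeta}(x-a)$, we get an isomorphism of $(\Lambda\times G)$-modules
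\begin{equation}\label{decomp}
H^1(P_{G,a}(\C),\C)\simeq H^1(P_{G,a}(\C),\C)^G\oplus\bigoplus_{\zeta\neq1}\,\bigoplus_{\rho\neq1}V_{\zeta,\rho}\otimes\rho^{\vee}.
\end{equation}
The stalk of $V_{\zeta,\rho}$ at $a$ is the first cohomology group of a sheaf on $C(\C)$. This sheaf vanishes at the $\ell d$ points above the roots of $f_a$ and is a local system of rank $\dim\rho$ elsewhere. Its monodromy around these points is the scalar $\zeta$, so it has no cohomology in degrees $0$ and $2$. Computing its Euler characteristic, we find
\begin{equation}\label{rank}
\dim V_{\zeta,\rho}=(2g-2+\ell d)\dim\rho.
\end{equation}

If $s$ is a root of $h$, then $\gamma_s$ acts on $\mathcal{F}_{\zeta,\rho}$ as the scalar $\zeta$. If $s\in B$, it acts as an involution whose $(-1)$-eigenspace has dimension $\dim\rho$. By (M2), $\gamma_s$ is diagonalizable on $V_{\zeta,\rho}$ and has exactly one eigenvalue $\lambda_s$ different from $1$, namely
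\begin{equation}\label{local}
\lambda_s=\left\{\begin{array}{lll}
\zeta^2&\mbox{with multiplicity }d\dim\rho&\mbox{if }h(s)=0,\\
-\zeta&\mbox{with multiplicity }\dim\rho&\mbox{if }s\in B.
\end{array}\right.
\end{equation}
In both cases $\lambda_s$ has order at least $7$, and by (\ref{rank}) the eigenvalue $1$ has multiplicity greater than $\frac12\dim V_{\zeta,\rho}$. The next lemma is of a classical kind, going back to Blichfeldt's work on finite linear groups.

\begin{lem}\label{group}
Let $V$ be a finite dimensional irreducible complex representation of a group $\Lambda$. Suppose that $\Lambda$ is generated by elements $\gamma_s$ which are diagonalizable on $V$ with eigenvalues in $\{1,\lambda_s\}$, where $\lambda_s$ is a root of unity of order at least $7$. Then $V$ is irreducible under every subgroup of finite index.
\end{lem}

\begin{proof}
It is enough to consider a normal subgroup $\Lambda'$ of finite index. By Clifford's theorem, $V$ is a semisimple $\Lambda'$-module and $\Lambda$ permutes its isotypic components transitively. If $\gamma_s$ had an orbit of length $k\geq2$ on these components, its set of eigenvalues would contain a coset of $\mu_k$. This is impossible as $\lambda_s\neq-1$. Hence there is only one component, and $V=V_0\otimes W$ with $V_0$ irreducible under $\Lambda'$. Each $\gamma\in\Lambda$ acts as a tensor product $\gamma_0\otimes\gamma_W$, and $\gamma\mapsto\gamma_W$ is an irreducible projective representation of the finite group $\Lambda/\Lambda'$.

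The operator $u_s=(\gamma_s)_W$ has finite order in $\mathrm{PGL}(W)$, so it is diagonalizable. Restricting $\gamma_s$ to $v\otimes W$, where $v$ is an eigenvector of $(\gamma_s)_0$, we see that $u_s$ can be rescaled to have eigenvalues in $\{1,\lambda_s\}$. Any two of these operators $u_s,u_t$ then generate a finite group $H$, since its image in $\mathrm{PGL}(W)$ and its determinant are both finite.

The algebra generated by $u_s$ and $u_t$ is generated by two idempotents, hence by two involutions. So the irreducible $H$-submodules of $W$ have dimension at most $2$. Suppose that one has dimension $2$. Neither $u_s$ nor $u_t$ is scalar on it, so their images in $\mathrm{PGL}_2(\C)$ have order at least $7$. A finite subgroup of $\mathrm{PGL}_2(\C)$ containing such an element is cyclic or dihedral, and all its elements of order at least $7$ lie in one cyclic subgroup. The image of $H$ would thus be cyclic, which contradicts irreducibility. Hence $W$ is a sum of characters of $H$, and $u_s$ commutes with $u_t$. As the $u_s$ act irreducibly on $W$, we conclude that $\dim W=1$.
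\end{proof}

\begin{lem}\label{mono}
Let $\Lambda'\subset\Lambda$ be a subgroup of finite index. The representations $V_{\zeta,\rho}$, for $\zeta\neq1$ and $\rho\neq1$, are irreducible and pairwise non-isomorphic as $\Lambda'$-modules.
\end{lem}

\begin{proof}
We may assume that $\Lambda'$ is normal. Irreducibility follows from (\ref{local}) and Lemma \ref{group}. Suppose that $V_{\zeta,\rho}$ and $V_{\zeta',\rho'}$ are isomorphic as $\Lambda'$-modules. The space of $\Lambda'$-maps between them is then a line, so $V_{\zeta',\rho'}\simeq V_{\zeta,\rho}\otimes\epsilon$ for a character $\epsilon$ of $\Lambda$. The eigenvalue $1$ of $\gamma_s$ accounts for more than half of the dimension of both $V_{\zeta,\rho}$ and $V_{\zeta',\rho'}$. Hence $\epsilon(\gamma_s)=1$ for all $s$, and $\epsilon=1$. Now (\ref{local}) at a root of $h$ gives $\zeta^2=\zeta'^2$, so that $\zeta=\zeta'$. By (M1) we have $\mathcal{F}_{\zeta,\rho}\simeq\mathcal{F}_{\zeta,\rho'}$, and Lemma \ref{push} gives $\rho\simeq\rho'$.
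\end{proof}

We have to transfer this information to one rational fibre, for all $G$ at the same time. Let $\bar{u}$ be a geometric point of $U$, and let $\Pi$ be the image of the arithmetic monodromy representation
$$\pi_1(U,\bar{u})\longrightarrow\prod_G\mathrm{GL}\left(H^1_{\mathrm{et}}(P_{G,\bar{u}},\Q_2)\right).$$
Each $a\in U(\Q)$ defines, up to conjugation, a homomorphism $r_a:\Gal(\Qbar/\Q)\rightarrow\Pi$. It describes the Galois action on the cohomology of all the $P_{G,a}$.

\begin{lem}\label{special}
There exists $a\in U(\Q)$ such that $r_a$ is surjective.
\end{lem}

\begin{proof}
Let $\pi'\subset\pi_1(U,\bar{u})$ be the open normal subgroup which acts trivially on $H^1_{\mathrm{et}}(D_{\bar{u}},\F_2)$. As $G$ is a $2$-group, the module $\F_2[G]$ has a filtration whose graded pieces are the trivial module $\F_2$. So the direct image of $\F_2$ under the $G$-cover $D_{G,a}\rightarrow D_a$ has a filtration, defined on the whole family over $U$, whose graded pieces are the constant sheaf $\F_2$. The induced filtration on $H^1_{\mathrm{et}}(D_{G,\bar{u}},\F_2)$ is stable under $\pi_1(U,\bar{u})$, and its graded pieces are subquotients of $H^1_{\mathrm{et}}(D_{\bar{u}},\F_2)$. Therefore $\pi'$ acts unipotently on this space, and it acts through a pro-$2$ group on $H^1_{\mathrm{et}}(D_{G,\bar{u}},\Z_2)$. Since this holds for every $G$, the image $\Pi'$ of $\pi'$ is an open normal pro-$2$ subgroup of $\Pi$.

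Next we show that $\Pi$ is topologically finitely generated. Pick any $a_0\in U(\Q)$. The group $\Pi$ is generated by the image of $\pi_1(U_{\Qbar})$, which is topologically finitely generated, and by the image of $r_{a_0}$. Let $K'$ be a finite extension of $K_{a_0}$ such that $r_{a_0}(\Gal(\Qbar/K'))\subset\Pi'$. By (\ref{good}), this image is the Galois group of a pro-$2$ extension of $K'$ unramified at all finite places not above $2$. There are only finitely many quadratic extensions of $K'$ with this property, so the image is topologically finitely generated. The same then holds for $\Pi$ and for $\Pi'$.

The end of the argument is that of (\cite{Serre} \S 10.6). The Frattini subgroup $\Phi$ of $\Pi'$ is open, and it is normal in $\Pi$. By Hilbert's irreducibility theorem, there exists $a\in U(\Q)$ such that the image $H$ of $r_a$ surjects onto $\Pi/\Phi$. Then $(H\cap\Pi')\Phi=\Pi'$, so $H$ contains $\Pi'$, and $H=\Pi$.
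\end{proof}

We fix $a$ as in Lemma \ref{special} and set $K:=K_a$. It remains to select suitable factors of the $P_{G,a}$.

Let $R$ be a nontrivial irreducible representation of $G$ over $\Q$. By a theorem of Roquette \cite{Roquette}, $\End_G(R)$ is either a subfield of $\Q(\mu_{2^{\infty}})$ or a totally definite quaternion algebra over a real subfield. In the second case the complex constituents $\rho$ of $R$ have Frobenius--Schur indicator $\nu(\rho)=-1$. For every $G$ we have
$$\sum_{\rho}\nu(\rho)\dim\rho=|\{\sigma\in G:\sigma^2=1\}|>0,$$
where $\rho$ runs over the irreducible complex representations of $G$. Since $\Gamma$ is infinite, it has infinitely many continuous irreducible complex representations. If almost all of them had indicator $-1$, this sum would be negative for large $G$. So the first case occurs for infinitely many pairwise non-isomorphic representations $R$ of $\Gamma$. Their dimensions are unbounded, because $\Gamma$ is topologically finitely generated and the finite subgroups of $\mathrm{GL}_m(\Q)$ have bounded order for each $m$.

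Take such a representation $R$ of some $G$, and let $F=\End_G(R)$. The simple factor of $\Q[G]$ attached to $R$ is a matrix algebra over the field $F$. Let $e$ be a primitive idempotent of this factor, and let $A\subset P_{G,a}$ be the image of a nonzero multiple of $e$ lying in $\Z[G]$. This is an abelian variety over $\Q$, and $A\otimes K$ has everywhere good reduction by (\ref{good}).

The representation $R\otimes\C$ is the sum of $[F:\Q]$ distinct irreducible representations, which are permuted by duality. The idempotent $e$ has rank one on each of them and kills all the others. Thus (\ref{decomp}) and (\ref{rank}) give
\begin{equation}\label{factor}
H^1(A(\C),\C)\simeq\bigoplus_{\zeta\neq1}\,\bigoplus_{\rho\subset R\otimes\C}V_{\zeta,\rho}
\end{equation}
and
\begin{equation}\label{dimension}
\dim A=\frac{\ell-1}{2}\cdot(2g-2+\ell d)\cdot\dim_{\Q}R.
\end{equation}

The action of $G\times\mu_{\ell}$ embeds $F\otimes_{\Q}\Q(\mu_{\ell})$ into $\End(A_{\Qbar})\otimes\Q$. Since $\ell$ is odd, this tensor product is the field $F(\mu_{\ell})$, of degree $(\ell-1)[F:\Q]$.

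Conversely, all endomorphisms of $A_{\Qbar}$ are defined over a single number field. As $r_a$ is surjective, their action on $H^1(A(\C),\Q)\otimes\Q_2$ commutes with an open subgroup of $\Pi$. The inverse image $\Lambda'$ of this subgroup in $\Lambda$ has finite index, and $\End(A_{\Qbar})\otimes\C$ acts faithfully on (\ref{factor}) by $\Lambda'$-linear maps. By Lemma \ref{mono}, the space of such maps has dimension $(\ell-1)[F:\Q]$. Hence
$$\End(A_{\Qbar})\otimes\Q=F(\mu_{\ell}).$$
Since $[F:\Q]\leq\dim_{\Q}R$, formula (\ref{dimension}) shows that the degree of this field is less than $\dim A$. Letting $R$ run through a sequence of such representations whose dimensions tend to infinity, we obtain the required abelian varieties $A_n$.
\end{proof}

\end{document}
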